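\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cm}{C^{\{m\}}}
\newcommand{\IntB}{\mathrm{Int}(\mathfrak{B})}

\begin{document}

\title{On Rossi's conjecture on complex varieties\\ in weakly pseudoconvex boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
Rossi conjectured in 1961 that an open set of weakly pseudoconvex points in a smooth pseudoconvex boundary is a union of complex varieties of positive dimension. We disprove this in every dimension $n\ge3$, and we show that the conjecture holds in a Denjoy--Carleman class if and only if the class is quasianalytic.}

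\section{Introduction}

Complex curves in the boundary of a pseudoconvex domain govern much of its function theory. They rule out peak functions and subelliptic estimates, and one would like to know when weaker forms of degeneracy force them to exist. Shcherbina \cite{Sh} proved that a compact set carries a strictly plurisubharmonic function exactly when its largest $1$-pseudoconcave subset, the \emph{nucleus}, is empty, and that the nucleus of a hypersurface of graph type in a complex surface is locally a union of holomorphic discs. He observed that in higher dimensions the jumps of the rank of the Levi form stand in the way of such a description. As an open instance of this difficulty he recalled the following problem of Rossi \cite[Conjecture 5.12]{Ro}.

\begin{conjecture}
Suppose that $\D$ is a smoothly bounded pseudoconvex domain in a complex manifold of dimension $n\ge3$. Write $\IntB$ for the interior, relative to $b\D$, of the set $\mathfrak B$ where the Levi form degenerates. Then every point of $\IntB$ lies on a complex variety of positive dimension contained in $b\D$.
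\end{conjecture}

Where the rank of the Levi form is locally constant, the varieties are supplied by the Frobenius theorem, see Freeman \cite{Fr}. This accounts for an open dense subset of $\IntB$. For real analytic boundaries the conjecture follows from the work of Diederich--Forn{\ae}ss \cite{DF}, D'Angelo \cite{DA} and Lempert \cite{Le}. In the opposite direction, Stolzenberg \cite{St}, Wermer \cite{We} and Duval--Levenberg \cite{DL} constructed polynomial hulls without analytic structure. From such a hull Sibony obtained a maximal plurisubharmonic function of class $C^{1,1}$ which is harmonic on no disc through certain points. His example is described in \cite{Du}, where Dujardin gave stronger examples of class $C^{1,\alpha}$. Maximal functions of class $C^2$ were studied recently by Yang--You \cite{YY}.

Here we settle the conjecture and find the exact amount of smoothness that it requires. Smoothness is measured on the usual scale between $C^\infty$ and real analytic functions.

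\begin{definition}\label{def}
Let $m=(m_k)$ be a sequence with $1=m_0\le m_1$, $m_k^2\le m_{k-1}m_{k+1}$ and $\sup_{k\ge1}(m_{k+1}/m_k)^{1/k}<\infty$. A smooth map $f$ belongs to the Denjoy--Carleman class $\Cm$ if near each point $\|D^kf\|\le C^{k+1}k!\,m_k$ for some $C$ and all $k$. The class is quasianalytic if it contains no nonzero germ with zero Taylor series.
\end{definition}

By the Denjoy--Carleman theorem, $\Cm$ is quasianalytic if and only if the series $\sum m_k/((k+1)m_{k+1})$ diverges. Thus the Gevrey classes $m_k=(k!)^\alpha$, $\alpha>0$, are not quasianalytic, while $m_k=\prod_{j=1}^k\log^\alpha(e+j)$ gives a quasianalytic class exactly for $\alpha\le1$.

\begin{main}
Let $n\ge3$. Rossi's conjecture holds for boundaries of class $\Cm$ in dimension $n$ if and only if $\Cm$ is quasianalytic. In particular, it is false for $C^\infty$ boundaries. More precisely:
\begin{enumerate}
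\item[(1)] If $\Cm$ is quasianalytic and $b\D$ is of class $\Cm$, then a complex curve contained in $b\D$ passes through every point of $\IntB$.
\item[(2)] If $\Cm$ is not quasianalytic, then for every $\varepsilon>0$ there are a bounded domain $\D\subset\C^n$ with a plurisubharmonic defining function of class $\Cm$, an open set $\mathcal U\subset b\D$ on which the Levi form has rank at most one, and a compact set $\mathcal E\subset\mathcal U$ with $\mathrm{area}(\mathcal E)>(1-\varepsilon)\,\mathrm{area}(\mathcal U)$, such that no complex curve contained in $b\D$ meets $\mathcal E$.
\end{enumerate}
\end{main}

A \emph{complex curve} through $p$ means the image of a nonconstant holomorphic germ $\gamma$ with $\gamma(0)=p$. It is a germ of a one-dimensional variety, possibly singular, and every germ of a variety of positive dimension at $p$ contains one.

Part (1) comes from a statement which does not involve pseudoconvexity: in a quasianalytic set, a complex curve passes through each point of infinite type (Theorem \ref{curves}). The proofs in the real analytic case complexify the defining function and rest on the Weierstrass theorems. A quasianalytic function need not have a complexification, and Weierstrass division fails for such functions \cite{Ch}. We solve instead an equation on small circles and apply quasianalyticity to the dependence of its solution on the radius.

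Section 2 collects the facts we need on Denjoy--Carleman classes and formal curves. The function behind the counterexample is built in Section 3, and Section 4 deals with the convergence of formal curves. The Main Theorem is proved in Section 5. In Section 6 we show that bounded quasianalytic domains are of finite type, describe the nucleus of a quasianalytic pseudoconvex boundary in any dimension, and answer the three questions on the core of a compact posed in \cite{Sh}.

\section{Preliminaries}

The conditions on $m$ imply that $m_jm_k\le m_{j+k}$, and that $m_{k+l}\le C_l^{k+1}m_k$ for fixed $l$. Hence $\Cm$ contains the real analytic functions and is stable under products, composition and differentiation. Definition \ref{def} and these stability properties apply also to maps between real Banach spaces.

Suppose that $\Cm$ is not quasianalytic. We then use the smaller class $C^{(m)}$ of functions for which $\|D^kf\|/(h^kk!\,m_k)$ is bounded on compact sets, uniformly in $k$, for \emph{every} $h>0$. It is a Fr\'echet space, it contains the real analytic functions and nonnegative functions with arbitrarily small nonempty support, and it is stable under composition. See \cite[Section 1.3]{Ho} and \cite{RS}.

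The following implicit function theorem is known (compare \cite{Ya}). We include the short proof.

\begin{lemma}\label{ift}
Let $H$ be a Banach space and let $\Psi$ be a map of class $\Cm$ from a neighbourhood of $0$ in $\R\times H$ to $H$ such that $\Psi(0,y)=y$. Then the solution $y(R)$ of $\Psi(R,y)=0$ with $y(0)=0$ is of class $\Cm$ near $R=0$.
\end{lemma}

\begin{proof}
The solution is smooth. Near the origin we have $\|(\partial_y\Psi)^{-1}\|\le2$ and $\|D^j\Psi\|\le C^jj!\,m_{j-1}$ for $j\ge1$. Put $x(R)=(R,y(R))$ and $x_k=\|x^{(k)}(R)\|/(k!\,m_{k-1})$. Then $x_1\le C_1$ for small $R$. We differentiate the identity $\Psi\circ x=0$ and use that $m_{j-1}m_{k_1-1}\cdots m_{k_j-1}\le m_{k-1}$ when $k_1+\dots+k_j=k$. This gives
\[
x_k\le2\sum_{j=2}^kC^j\sum_{k_1+\dots+k_j=k}x_{k_1}\cdots x_{k_j},\qquad k\ge2 .
\]
Thus $x_k$ is at most the $k$-th Taylor coefficient of the holomorphic solution $c(\lambda)$, $c(0)=0$, of $c=C_1\lambda+2\sum_{j\ge2}(Cc)^j$. These coefficients grow at most geometrically.
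\end{proof}

Let now $r$ be a smooth real function on an open subset of $\C^n$. Its \emph{type} at $p$, in the sense of D'Angelo, is
\[
\Delta(p)=\sup_\gamma\ \nu(r\circ\gamma)/\nu(\gamma-p),
\]
where $\nu$ is the order of vanishing at $0$ and $\gamma$ runs over the nonconstant holomorphic germs with $\gamma(0)=p$. The Taylor series of a smooth germ $f$ is written $\hat f(Z,W)$, with $W$ in the place of $\bar Z$. A bar over a formal series means conjugation of its coefficients. A \emph{formal curve} is a nonzero element $\gamma$ of $(t\C[[t]])^n$. It is \emph{null at $p$} if the Taylor series of $r$ at $p$ satisfies
\[
\hat r(\gamma(t),\bar\gamma(s))=0\quad\text{in }\C[[t,s]].
\]
Every ideal of infinite codimension in $\C[[Z]]$ vanishes on some formal curve. Indeed, it lies in a prime ideal with one-dimensional quotient, and the normalization of that quotient is $\C[[t]]$.

For hypersurfaces the next statement amounts to D'Angelo's theorem on the local boundedness of the type \cite{DA}, combined with a result of Forn{\ae}ss--Lee--Zhang \cite{FLZ}. We give a direct argument.

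\begin{proposition}\label{formal}
Suppose that $p_j\to p$ and $\Delta(p_j)\to\infty$, infinite values being allowed. Then there is a formal curve which is null at $p$.
\end{proposition}

\begin{proof}
Choose germs $\gamma_j$ at $p_j$, of order $\nu_j=\nu(\gamma_j-p_j)$, such that $\nu(r\circ\gamma_j)/\nu_j\to\infty$. Let $\mathfrak m$ be the maximal ideal of $\C[[Z]]$ and $V_k$ the finite dimensional space of linear functionals on $\C[[Z]]$ that vanish on $\mathfrak m^k$. Let $\Lambda_{j,k}\subset V_k$ be spanned by the functionals
\[
h\mapsto\text{the coefficient of $t^i$ in }h(\gamma_j(t)-p_j),\qquad 0\le i<k\nu_j .
\]
Testing on the powers of a suitable coordinate shows that $\dim\Lambda_{j,k}\ge k$. These spaces increase with $k$, and together with $\lambda$ they contain $h\mapsto\lambda(gh)$ for every $g\in\C[[Z]]$. For fixed $k$ and large $j$, the functional $\lambda\otimes\bar\mu$ annihilates the Taylor series of $r$ at $p_j$ whenever $\lambda,\mu\in\Lambda_{j,k}$.

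Along a diagonal subsequence, each $\Lambda_{j,k}$ converges in a Grassmannian of $V_k$ to a space $\Lambda_k$ with the same properties at $p$. Put $\Lambda=\bigcup\Lambda_k$. Its annihilator $J\subset\C[[Z]]$ is an ideal of infinite codimension, so $J$ vanishes on a formal curve $\gamma$. Since $\C[[Z]]$ is the algebraic dual of $\bigcup V_k$, every element of $\bigcup V_k$ which vanishes on $J$ belongs to $\Lambda$. This applies to the functionals which send $h$ to the coefficients of $h\circ\gamma$. Hence all coefficients of $\hat r(\gamma(t),\bar\gamma(s))$ are zero.
\end{proof}

\section{Construction and properties of the function $u$}

In this section $n\ge2$, $\B$ is the open unit ball of $\C^n$ and $\mathbb D$ is the unit disc. We fix a nonempty polynomially convex compact set $K\subset\B$ which contains no complex curve. We shall surround $K$ by \emph{pairwise disjoint} tubes around algebraic hypersurfaces in such a way that every curve through a point of $K$ crosses one of them. Polynomial tubes, and potentials attached to them, appear in \cite{We} and \cite{Du}. The idea of placing hypersurfaces around a prescribed polynomially convex set is used in \cite{DL}.

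\begin{lemma}\label{tubes}
There are polynomials $P_1,P_2,\dots$ such that
\begin{enumerate}
\item[(1)] the set $K$ and the sets $T_j=\{z\in\overline\B:|P_j(z)|\le1\}$ are pairwise disjoint;
\item[(2)] if $f:\mathbb D\to\C^n$ is holomorphic and nonconstant and $f(0)\in K$, then $P_j\circ f$ has a zero for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed by induction, keeping the union of $K$ and of the tubes already chosen polynomially convex. Let $T=T_1\cup\dots\cup T_{j-1}$ and $X=K\cup T$. The set $X$ has a compact polynomially convex neighbourhood $Y'\cup Y''$, where $Y'\supset K$ and $Y''\supset T$ are disjoint and compact. Choose $0<\rho_j<1/j$ so that $Y'$ contains the closed $\rho_j$-neighbourhood of $K$. Let $\mathcal A_j$ be the family of holomorphic maps $f:\mathbb D\to\C^n$ with
\[
f(0)\in K,\qquad\sup_{\mathbb D}|f-f(0)|\le\rho_j,\qquad\max_{|t|\le1/2}|f(t)-f(0)|\ge\rho_j/j .
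\]
This family is compact for locally uniform convergence, and it consists of nonconstant maps into $Y'$.

Every $f\in\mathcal A_j$ takes a value outside $K$. By polynomial convexity there is a polynomial which vanishes at that value and has no zero on $K$. By the Hurwitz theorem it also has a zero on the image of every map close to $f$. Multiplying finitely many such polynomials, we obtain a polynomial $Q$ without zeros on $K$ such that $Q\circ f$ has a zero for each $f\in\mathcal A_j$.

Every polynomial sufficiently close to $Q$ on $Y'$ has these two properties as well. The first is clear. If the second failed, we would find $Q_k\to Q$ on $Y'$ and $f_k\to f$ in $\mathcal A_j$ with $Q_k\circ f_k$ free of zeros. This contradicts the Hurwitz theorem, since $Q\circ f$ has a zero and $Q(f(0))\ne0$. The Oka--Weil theorem now gives a polynomial $P$, close to $Q$ on $Y'$ and to $1$ on $Y''$, which has no zero on $X$ and such that $P\circ f$ has a zero for each $f\in\mathcal A_j$.

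Approximating $1/P$ on $X$, we find a polynomial $g$ with $|gP-1|\le1/3$ on $X$. Put $P_j=P/\eta$, with $\eta>0$ so small that $|gP|\le1/3$ on $T_j$. The polynomial $gP$ maps the polynomially convex sets $X$ and $T_j$ into disjoint closed discs. They are therefore disjoint, and their union is polynomially convex by Kallin's lemma \cite[Theorem 1.6.19]{Sto}. This completes the induction and proves (1).

Let $f$ be as in (2), and let $\mu=\nu(f-f(0))$. For large $j$ there is $s_j>0$ with $\max_{|t|\le s_j}|f-f(0)|=\rho_j$, and $s_j\to0$. Then
\[
\rho_j^{-1}\max_{|t|\le s_j/2}|f-f(0)|\longrightarrow2^{-\mu}.
\]
So the map $t\mapsto f(s_jt)$ belongs to $\mathcal A_j$ for large $j$, and (2) follows.
\end{proof}

Suppose that $\Cm$ is not quasianalytic. Integrating twice a nonnegative bump function supported in $(-1,0)$, we get a convex nondecreasing function $\theta\in C^{(m)}(\R)$ which vanishes on $(-\infty,-1]$ and is positive, affine and increasing on $[0,\infty)$.

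\begin{theorem}\label{function}
If $\Cm$ is not quasianalytic, then there is a nonnegative plurisubharmonic function $u\in\Cm(\C^n)$ such that
\begin{enumerate}
\item[(1)] $dd^cu$ has rank at most one at every point of $\B$;
\item[(2)] if $f:\mathbb D\to\C^n$ is holomorphic and nonconstant and $f(0)\in K$, then $u\circ f$ is not harmonic.
\end{enumerate}
\end{theorem}

\begin{proof}
The functions $u_j=\theta(\log|P_j|)$ vanish near the zeros of $P_j$. They are nonnegative, plurisubharmonic and of class $C^{(m)}$. The form $dd^cu_j$ is a multiple of $i\,dP_j\wedge d\bar P_j$ and vanishes where $|P_j|>1$. As $C^{(m)}(\C^n)$ is a Fr\'echet space, the series $u=\sum\varepsilon_ju_j$ converges in it for suitable $\varepsilon_j>0$. At each point of $\B$ at most one of the forms $dd^cu_j$ is nonzero, because the tubes $T_j$ are disjoint. This gives (1).

Let $f$ be as in (2). By Lemma \ref{tubes}, for large $j$ the nonnegative function $u_j\circ f$ is positive at $0$ and has a zero in $\mathbb D$. So it is not harmonic. Since all terms of the series for $u\circ f$ are subharmonic, $u\circ f$ is not harmonic either.
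\end{proof}

\section{Convergence of formal curves}

Throughout this section $\Cm$ is quasianalytic. Our aim is the following result.

\begin{theorem}\label{curves}
Let $r$ be a real function of class $\Cm$ on an open set $\Omega\subset\C^n$. A complex curve contained in $\{r=0\}$ passes through $p$ if and only if $\Delta(p)=\infty$. The set of such points is closed in $\Omega$.
\end{theorem}

We first show that formal holomorphic solutions of a nondegenerate system converge. Let $\Gamma\in\C[[t]]^d$, and let $F(t,X)$ be a smooth germ at $(0,\Gamma(0))\in\C\times\C^d$. We denote by $F^*$ the series in $t,s$ obtained by substituting $t,\Gamma(t),s,\bar\Gamma(s)$ for $t,X,\bar t,\bar X$ in the Taylor series of $F$. By $\partial_XF$ we mean the matrix of the derivatives $\partial F_k/\partial X_i$. No derivatives in $\bar X$ enter it.

\begin{proposition}\label{converge}
Let $F$ be a germ of class $\Cm$ with values in $\C^e$ such that $F^*=0$. If $(\partial_XF)^*v\ne0$ for every nonzero $v\in\C[[t]]^d$, then $\Gamma$ converges.
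\end{proposition}

The normalization in the first step below is the one familiar from the theorems of Tougeron and Artin \cite{Ar}.

\begin{proof}
\emph{Step 1. A square system.} Consider the $\C[[t]]$-module generated by the row vectors $\partial_s^j(\partial_XF_k)^*(t,0)$, for all $j$ and $k$. By hypothesis it has rank $d$. It is free, and by Nakayama's lemma $d$ of the generators form a basis. Let them correspond to the indices $(j_i,k_i)$, let $A(t)$ be the matrix with these rows, and put $l=\max j_i$. For a holomorphic map $X(t)$ define
\[
G[X](t)=\Big(\partial_{\bar t}^{\,j_i}\big(F_{k_i}(t,X(t))\big)\Big)_{i=1}^d=G\big(t,X,\overline{X'},\dots,\overline{X^{(l)}}\big).
\]
Here $G$ is a polynomial in the \emph{conjugated} derivatives, whose coefficients are functions of $(t,X)$ of class $\Cm$. We extend the operation $*$ to such expressions in the obvious way. Then $G^*=0$, and the rows of $(\partial_XG)^*$ are $\partial_s^{j_i}(\partial_XF_{k_i})^*$. All their Taylor coefficients in $s$ lie in our module, so that
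\[
(\partial_XG)^*=U(t,s)A(t),\qquad U(t,0)=\mathrm{Id},
\]
for a matrix $U$ over $\C[[t,s]]$.

Choose $a\ge0$ such that $t^aA^{-1}$ has no pole, and a polynomial matrix $B(t)$ congruent to $t^aA^{-1}$ modulo $t^{a+1}$. Then $AB=t^a(\mathrm{Id}+O(t))$. Hence $t^aB^{-1}$ has no pole, and
\begin{equation}\label{lead}
(\partial_XG)^*B=t^a\,\mathrm{Id}+\text{terms of degree}>a .
\end{equation}
Put $N=a+2l+1$, and let $\Gamma_0$ be the Taylor polynomial of $\Gamma$ of degree $N+a+l$. Then
\[
\Gamma=\Gamma_0+t^NB(t)\,Y(t),\qquad Y=\sum_{i\ge1}Y_it^i\in\C[[t]]^d,
\]
and it suffices to prove that $Y$ converges.

\smallskip
\emph{Step 2. An equation on the circle.} Let $W^k$ be the Sobolev space of functions $\phi=\sum\phi_i\tau^i$ on $|\tau|=1$, with $\|\phi\|_k^2=\sum(1+|i|)^{2k}|\phi_i|^2$. For $k\ge1$ it is a Banach algebra contained in $C^{k-1}$. Let $\Pi$ be the projection onto the frequencies $i\ge0$. We put $H=(\Pi W^{l+1})^d$ and view its elements as holomorphic maps on the disc. For $y\in H$ and small real $R\ne0$ set
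\[
X(t)=\Gamma_0(t)+t^NB(t)\,y(t/R),\qquad\Phi(R,y)=\Pi\big(\tau^{-N-a}\,G[X](R\tau)\big).
\]
For $0\le j\le l$ we have
\begin{equation}\label{jets}
X^{(j)}(R\tau)=\Gamma_0^{(j)}(R\tau)+R^{N-j}\,\partial_\tau^j\big(\tau^NB(R\tau)y(\tau)\big).
\end{equation}
The right side is a polynomial map of $(R,y)$ with values in $(W^{l+1-j})^d$. In particular $\Phi$ is also defined for $R=0$.

We claim that near the origin $\Phi$ is a map of class $\Cm$ into $H$, so that no derivatives are lost. Each component of $\tau^{-N-a}G[X](R\tau)$ is a finite sum of products $\phi\bar h$. Here $\phi=\tau^{-N-a}f(R\tau,X(R\tau))$ with $f\in\Cm$, and $h\in\Pi W^1$ depends polynomially on $(R,y)$. The operator $v\mapsto f\circ v$ is smooth on a small ball of maps of class $W^{l+1}$. Its $k$-th differential is given by multiplication with $(D^kf)\circ v$, so it has norm at most
\[
C^{k+1}\|f\|_{C^{k+l+1}}\le C_1^{k+1}k!\,m_k .
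\]
Thus $(R,y)\mapsto\phi\in W^{l+1}$ is of class $\Cm$. Since $h$ is holomorphic,
\[
\|\Pi(\phi\bar h)\|_{l+1}\le\sum_{i\ge0}|h_i|\,\|\Pi(\tau^{-i}\phi)\|_{l+1}\le C\,\|h\|_1\|\phi\|_{l+1}.
\]
The claim follows.

\smallskip
\emph{Step 3. The leading term.} Fix $y$, and expand $G[X](R\tau)$ about the jet of $\Gamma_0$, uniformly on the circle. By \eqref{jets} the increments of the arguments are $O(R^{N-l})$. The $l$-jets of $\Gamma_0$ and $\Gamma$ agree modulo $t^{N+a+1}$. We obtain four contributions.
\begin{enumerate}
\item[(a)] The term $G[\Gamma_0](R\tau)$ is $O(R^{N+a+1})$, because $G^*=0$.
\item[(b)] By \eqref{lead}, the term with $\partial_XG$ equals $(R\tau)^{N+a}y+O(R^{N+a+1})$.
\item[(c)] The terms with derivatives of $G$ in $\bar X,\overline{X'},\dots,\overline{X^{(l)}}$ have the form $R^{N-l}c(R\tau)\overline{h(\tau)}$, where $c$ is smooth and $h$ is holomorphic and bounded uniformly in $R$. Up to $O(R^{N+a+1})$ we may replace $c$ by its Taylor polynomial of degree $a+l$. The result has only frequencies $\le a+l<N+a$, so it does not contribute to $\Phi$.
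\item[(d)] The quadratic remainder is $O(R^{2N-2l})=O(R^{N+a+1})$.
\end{enumerate}
Hence $\Phi(R,y)=R^{N+a}y+O(R^{N+a+1})$ in $L^2$. As $\Phi$ is smooth with values in $H$, this determines its derivatives in $R$ at $R=0$ up to order $N+a$. By Taylor's formula with integral remainder, $\Psi=R^{-N-a}\Phi$ is of class $\Cm$ and $\Psi(0,y)=y$. Lemma \ref{ift} gives a curve $y(R)\in H$ of class $\Cm$ on an interval $|R|<R_0$, with $y(0)=0$ and $\Psi(R,y(R))=0$.

\smallskip
\emph{Step 4. Comparison with the formal solution.} Put $y^k(R)=\sum_{i\le k}Y_iR^i\tau^i\in H$. The corresponding map $X(t)$ is a polynomial independent of $R$ and congruent to $\Gamma$ modulo $t^{N+k+1}$. So $G[X]$ is a smooth function of $t$ which vanishes to order at least $N+k+1-l$. It follows that $\Psi(R,y^k(R))=O(R^{k+1-l-a})$ in $H$. Near the origin the maps $\Psi(R,\cdot)$ have uniformly Lipschitz inverses, and therefore
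\[
y(R)-y^k(R)=O(R^{k+1-l-a})\qquad\text{for every }k .
\]
Let $c_i(R)$ be the $i$-th Fourier coefficient of $y(R)$. The function $c_i(R)-Y_iR^i$ is of class $\Cm$ on $|R|<R_0$ and has zero Taylor series at $0$. By quasianalyticity it vanishes on the whole interval. Thus for a fixed $R\in(0,R_0)$ the vectors $Y_iR^i$ are the Fourier coefficients of $y(R)$. In particular they are bounded, and $Y$ converges.
\end{proof}

The single equation $r=0$ is far from satisfying the hypothesis of Proposition \ref{converge}, and null formal curves may diverge, for instance inside a complex surface contained in $\{r=0\}$. The next lemma produces the missing equations. It is a formal version of the argument with Segre varieties in \cite{DF}.

Let $r$ be a real germ of class $\Cm$ at $0\in\C^n$, $n\ge2$, and write $Z=(z_1,Z')$. Let $\gamma$ be a null formal curve whose first component is $t^q$. We denote by $\mathcal R\subset\C[[Z,s]]$ the ring of finite sums
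\begin{equation}\label{ring}
g(Z,s)=\sum_i\hat f_i(Z,\bar\gamma(s))\,\beta_i(s),
\end{equation}
where the $f_i$ are complex valued germs of class $\Cm$ and $\beta_i\in\C[[s]]$. This ring is stable under differentiation in $Z$ and in $s$. Its ideal
\[
\mathfrak p=\{g\in\mathcal R:g(\gamma(t),s)=0\}
\]
is stable under $\partial_s$. Let $\K=\C((t))$.

\begin{lemma}\label{rank}
If the hyperplane $\{z_1=0\}$ contains no null formal curve, then the vectors $\partial_{Z'}g(\gamma(t),0)$, $g\in\mathfrak p$, span $\K^{n-1}$.
\end{lemma}

\begin{proof}
Suppose that they span a space of dimension $\kappa<n-1$. For $g\in\mathfrak p$, all Taylor coefficients in $s$ of $\partial_{Z'}g(\gamma(t),s)$ lie in this space. Consequently every minor of order $\kappa+1$ of the Jacobian matrix in $Z'$ of elements of $\mathfrak p$ again belongs to $\mathfrak p$.

Let $I\subset\C[[Z]]$ be the ideal generated by the series $g(Z,0)$, $g\in\mathfrak p$. It contains all Taylor coefficients in $s$ of the elements of $\mathfrak p$. Introduce variables $y=(y_2,\dots,y_n)$, and let $J\subset\K[[y]]$ be the ideal generated by the series
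\[
\tilde g(y)=g(\gamma(t)+(0,y),0),\qquad g\in\mathfrak p .
\]
These have no constant term. Take $\kappa$ of them with independent linear parts as the first members of a formal coordinate system $x_1,\dots,x_{n-1}$, and complete this system by some of the $y_i$. Each derivative $\partial\tilde g/\partial x_{n-1}$ is a unit times a minor of order $\kappa+1$ of the Jacobian matrix of $(x_1,\dots,x_\kappa,\tilde g)$ in $y$, so it lies in $J$. Thus $J$ is a proper ideal stable under $\partial/\partial x_{n-1}$, and therefore it vanishes on the $x_{n-1}$-axis. Parametrize this axis by $y(\epsilon)\in(\epsilon\K[[\epsilon]])^{n-1}$, and put
\[
\Sigma(t,\epsilon)=\gamma(t)+(0,y(\epsilon)),\qquad
\mathfrak P=\{h\in\C[[Z]]:h\circ\Sigma=0\text{ in }\K[[\epsilon]]\}.
\]
Here $h\circ\Sigma$ is defined by Taylor expansion about $\gamma(t)$.

The ideal $\mathfrak P$ is prime, contains $I$, and is contained in the prime ideal $\mathfrak q\ne\mathfrak m$ of series vanishing on $\gamma$. The last inclusion is strict. Indeed, if $y_i(\epsilon)\ne0$, then the product $\prod_{\omega^q=1}(z_i-\gamma_i(\omega t))$, viewed as a series in $z_1=t^q$ and $z_i$, lies in $\mathfrak q\setminus\mathfrak P$. Hence $\dim\C[[Z]]/\mathfrak P\ge2$. The ideal $\mathfrak P+(z_1)$ therefore has infinite codimension, and it vanishes on a formal curve $\delta$. We show that $\delta$ is null, which contradicts the hypothesis.

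For $\alpha,\beta\in\{\gamma,\delta,\Sigma\}$, not both equal to $\Sigma$, write $\alpha\perp\beta$ if $\hat r(\alpha,\bar\beta)=0$, the variable $t$ being renamed $s$ in $\bar\beta$. This means that the coefficients of $\hat r(Z,\bar\beta)$ with respect to $s$ and $\epsilon$, which are series in $Z$, vanish on $\alpha$. The relation is symmetric because $r$ is real.

Since $\hat r(Z,\bar\gamma(s))\in\mathfrak p$, its coefficients lie in $I\subset\mathfrak P$. So $\Sigma\perp\gamma$, and hence $\gamma\perp\Sigma$. After multiplication by a power of $s$, the coefficient of $\epsilon^j$ in $\hat r(Z,\bar\Sigma(s,\epsilon))$ has the form \eqref{ring}, with derivatives of $r$ as the $f_i$. It belongs to $\mathfrak p$ because $\gamma\perp\Sigma$. Thus all coefficients of $\hat r(Z,\bar\Sigma)$ lie in $I$, which gives $\delta\perp\Sigma$. By symmetry $\Sigma\perp\delta$, that is, the coefficients of $\hat r(Z,\bar\delta)$ lie in $\mathfrak P$. Hence $\delta\perp\delta$.
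\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Every point of a complex curve in $\{r=0\}$ has infinite type. By Proposition \ref{formal}, both assertions will follow once we prove this: \emph{if some formal curve is null at $p$, then a complex curve in $\{r=0\}$ passes through $p$.}

Let $p=0$. It is enough to find a convergent null curve $\gamma$, because then $r\circ\gamma$ is of class $\Cm$ and has zero Taylor series, so it vanishes. We use induction on $n$. If $\{z_1=0\}$ contains a null formal curve, we restrict $r$ to this hyperplane. Otherwise we take any null formal curve $\gamma$ and reparametrize it so that $\gamma_1=t^q$. For $n=1$ this finishes the proof. For $n\ge2$ we show that $\gamma$ converges.

Put $f^*=\hat f(\gamma(t),\bar\gamma(s))$. An element of $\mathfrak p$, written as in \eqref{ring}, is a linear relation among the $f_i^*$ over the field $\C((s))$. The space of relations among finitely many vectors is spanned by the relations of minimal support. We divide each of these by one of its coefficients of lowest order in $s$. Lemma \ref{rank} then gives finitely many elements
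\[
g_k=\hat f_{k0}(Z,\bar\gamma(s))+\sum_{i=1}^{\mu_k}\hat f_{ki}(Z,\bar\gamma(s))\,\beta_{ki}(s)\in\mathfrak p,\qquad\mu_k\ge0,\quad\beta_{ki}\in\C[[s]],
\]
with the following properties:
\begin{enumerate}
\item[(i)] the vectors $\partial_{Z'}g_k(\gamma(t),s)$ annihilate no common nonzero vector of $\K^{n-1}$;
\item[(ii)] for each $k$ the series $f_{k1}^*,\dots,f_{k\mu_k}^*$ are linearly independent over $\C((s))$.
\end{enumerate}

We treat the coefficients as additional unknowns. Let $X=(Z',b)$ with $b=(b_{ki})$, and let $F$ consist of the functions
\[
E_k(t,X)=f_{k0}(t^q,Z')+\sum_{i=1}^{\mu_k}f_{ki}(t^q,Z')\,\bar b_{ki}
\]
together with their conjugates $\bar E_k$. Let $\Gamma=(\gamma_2,\dots,\gamma_n,(\bar\beta_{ki}(t)))$. Then $F^*=0$. Suppose that $(\partial_XF)^*$ annihilates a vector $(v,w)$ with entries in $\C[[t]]$. Since $\partial_bE_k=0$, the rows belonging to the $E_k$ give $v=0$ by (i). The rows belonging to the $\bar E_k$ then give, after conjugation, $\sum_if_{ki}^*\,\bar w_{ki}(s)=0$. So $w=0$ by (ii). By Proposition \ref{converge}, $\Gamma$ converges, and hence so does $\gamma$.
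\end{proof}

\section{Proof of the Main Theorem}

We treat the two alternatives in turn.

\medskip
\noindent{\bf Case 1.} {\sl The class $\Cm$ is quasianalytic.}

\medskip
The rank of the Levi form is lower semicontinuous, so it is locally constant on an open dense subset of $\IntB$. On that subset the null spaces of the Levi form make up an integrable distribution, whose leaves are complex manifolds of positive dimension \cite{Fr}. Hence the points lying on complex curves in $b\D$ are dense in $\IntB$. By Theorem \ref{curves}, applied to local defining functions, these points form a closed subset of $b\D$. This proves (1).

\medskip
\noindent{\bf Case 2.} {\sl The class $\Cm$ is not quasianalytic.}

\medskip
Let $\B$ be the unit ball of $\C^{n-1}$, and let $S\subset[-1,1]$ be a Cantor set. The planar set $S+iS$ has connected complement. So for $\rho<1$ the compact set
\[
K=(S+iS)^{n-1}\cap\rho\overline\B
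\]
is polynomially convex. It is totally disconnected, and hence contains no complex curve. We choose $S$ and $\rho$ so that $\mathrm{vol}(K)>(1-\varepsilon)\mathrm{vol}(\B)$. With $u$ given by Theorem \ref{function}, put
\[
\varrho(z,w)=|w|^2e^{u(z)}+\theta(\log|z|-1)-1,\qquad\D=\{(z,w)\in\C^{n-1}\times\C:\varrho<0\}.
\]
The function $\varrho$ is plurisubharmonic and of class $\Cm$, and $\D$ is a bounded Hartogs domain over a ball. At a boundary point with $w\ne0$ we have $\partial\varrho/\partial w\ne0$. At a boundary point with $w=0$ we have $\theta=1$, hence $\theta'>0$, and the radial derivative of $\varrho$ in $z$ is positive. So $\varrho$ is a defining function.

Let $\mathcal U=b\D\cap\{z\in\B\}$ and $\mathcal E=b\D\cap\{z\in K\}$. The set $\mathcal U$ is given by the equation $\log|w|^2+u(z)=0$. The projection to $z$ identifies its Levi form, up to a positive factor, with $dd^cu$. So this form has rank at most $1<n-1$, and $\mathcal U\subset\IntB$. We may replace $u$ by a small positive multiple of itself. Then $\mathcal U$ is $C^1$-close to $\B\times\{|w|=1\}$, and $\mathrm{area}(\mathcal E)>(1-\varepsilon)\,\mathrm{area}(\mathcal U)$.

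Finally, let $(f,h):\mathbb D\to\mathcal U$ be holomorphic with $f(0)\in K$. Then $h$ has no zeros, so $u\circ f=-\log|h|^2$ is harmonic. By Theorem \ref{function}, $f$ is constant. Hence $|h|$ is constant, and so is $h$. Thus no complex curve in $b\D$ passes through a point of $\mathcal E$. This proves (2). \hfill$\Box$

\section{Applications and open questions}

We turn to the consequences of these results for the objects introduced in \cite{Sh}. A closed set $A$ is $1$-pseudoconcave if and only if no smooth strictly plurisubharmonic function, defined near a point of $A$, has a local maximum on $A$ at that point (see \cite{Sl86} and \cite[Section 2]{Sh}). The nucleus $\mathfrak n(\mathcal K)$ of a compact set $\mathcal K$ is its largest $1$-pseudoconcave subset. By the Main Theorem of \cite{Sh}, it is empty if and only if there is a smooth strictly plurisubharmonic function near $\mathcal K$. We write $\mathfrak v(\mathcal K)$ for the union of the complex curves contained in $\mathcal K$.

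\medskip
\noindent{\bf 1.\,\,Domains of finite type.} Diederich and Forn{\ae}ss \cite{DF} proved that a compact real analytic subset of $\C^n$ contains no complex curve. Their theorem extends to every quasianalytic class.

\begin{theorem}\label{compact}
Let $\mathcal K$ be a compact subset of a complex manifold which is locally the zero set of a real function from a quasianalytic class $\Cm$. Then $\mathfrak v(\mathcal K)$ is compact and $\mathfrak v(\mathcal K)\subset\mathfrak n(\mathcal K)$. In particular, every bounded domain in $\C^n$ with quasianalytic boundary is of finite type.
\end{theorem}

\begin{proof}
The set $\mathfrak v(\mathcal K)$ is closed by Theorem \ref{curves}. It is $1$-pseudoconcave, because a strictly plurisubharmonic function has no local maximum on a complex curve. In $\C^n$ it must be empty, as the function $|Z|^2$ shows. By Theorem \ref{curves} all points of $\mathcal K$ then have finite type.
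\end{proof}

By Catlin's theorem \cite{Ca87}, it follows that the $\bar\partial$-Neumann problem is subelliptic on every bounded pseudoconvex domain in $\C^n$ with quasianalytic boundary.

\medskip
\noindent{\bf 2.\,\,The nucleus of a pseudoconvex boundary.} The next result is a higher dimensional counterpart of \cite[Theorem 5.4]{Sh}. For real analytic boundaries its last assertion is due to Sibony \cite[Section 2]{Si}.

\begin{theorem}\label{nucleus}
Let $\D$ be a relatively compact pseudoconvex domain with quasianalytic boundary in a complex manifold. Then $\mathfrak n(b\D)$ is the union of the complex curves contained in $b\D$. Consequently, there is a smooth strictly plurisubharmonic function near $b\D$ if and only if $b\D$ contains no complex curve.
\end{theorem}

\begin{proof}
One inclusion is given by Theorem \ref{compact}. Suppose that $p\in\mathfrak n(b\D)\setminus\mathfrak v(b\D)$. By Theorem \ref{curves}, $p$ has finite type. By the results of Catlin \cite{Ca84,Ca87}, a smooth pseudoconvex boundary has property (P) near such a point. That is, there is a coordinate ball $Q=\{|Z|\le\rho\}$ centred at $p$ such that, for every $A>0$, some smooth function $\lambda$ defined near $Q\cap b\D$ satisfies $0\le\lambda\le1$ and $dd^c\lambda\ge A\,dd^c|Z|^2$ on $Q\cap b\D$.

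For $A>2\rho^{-2}$ the function $\lambda-2\rho^{-2}|Z|^2$ is strictly plurisubharmonic near $Q\cap b\D$. It is nonnegative at $p$ and negative on $bQ\cap b\D$. So it has a local maximum on $\mathfrak n(b\D)$, which is impossible.
\end{proof}

The counterexample of Section 5 lies in $\C^n$, so the nucleus of its boundary is empty. The global problem for smooth boundaries therefore remains open.

\medskip
\noindent{\bf Question 1.} Let $\D$ be a relatively compact pseudoconvex domain with $C^\infty$ boundary such that $\mathfrak n(b\D)\ne\emptyset$. Must $b\D$ contain a complex curve?

\medskip
In our counterexample the Levi form vanishes to infinite order along $\mathcal E$. This suggests a second problem.

\medskip
\noindent{\bf Question 2.} Does Rossi's conjecture hold for $C^\infty$ boundaries in $\C^3$ at those points where the Levi form vanishes only to finite order?

\medskip
\noindent{\bf 3.\,\,The core and the nucleus.} Let $\mathcal P(\mathcal K)$ be the set of smooth plurisubharmonic functions defined near a compact set $\mathcal K$. The \emph{core} $\mathfrak c(\mathcal K)$ is the compact set of those points of $\mathcal K$ at which no member of $\mathcal P(\mathcal K)$ is strictly plurisubharmonic. Questions 1--3 of \cite{Sh} ask whether the core always contains the nucleus, whether it is $1$-pseudoconcave, and whether it splits into $1$-pseudoconcave sets on which the members of $\mathcal P(\mathcal K)$ are constant. The answers are no, yes and yes. They do not depend on the preceding sections, and the two positive ones adapt the arguments given for the core of a manifold by Poletsky--Shcherbina \cite{PS} and S{\l}odkowski \cite{Sl19}.

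\begin{theorem}
The core $\mathfrak c(\mathcal K)$ is $1$-pseudoconcave. It is a disjoint union of compact $1$-pseudoconcave sets on each of which every $\varphi\in\mathcal P(\mathcal K)$ is constant. It can be strictly smaller than $\mathfrak n(\mathcal K)$.
\end{theorem}

\begin{proof}
Call two points of $\mathcal K$ equivalent if $\mathcal P(\mathcal K)$ does not separate them. The equivalence classes are compact. A function which is strictly plurisubharmonic at $x$ can be perturbed in an arbitrarily small neighbourhood of $x$. So each point outside the core is a class by itself, and the core is a union of classes.

Suppose that a class $E\subset\mathfrak c(\mathcal K)$ is not $1$-pseudoconcave. Then there are a closed coordinate ball $Q$ centred at a point $x\in E$ and a smooth strictly plurisubharmonic function $v$ near $Q$ such that $v(x)>0$ and $v<0$ on $E\cap bQ$. The compact set $L=\mathcal K\cap bQ\cap\{v\ge0\}$ misses $E$. Hence there are positive functions $\varphi_1,\dots,\varphi_k\in\mathcal P(\mathcal K)$, with values $c_i$ at $x$, such that $\sum(\varphi_i-c_i)^2>0$ on $L$. Put
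\[
\alpha=\sum(\varphi_i^2+c_i^2),\qquad\beta=2\sum c_i\varphi_i+\eta v .
\]
For small $\eta>0$ we have $\alpha>\beta$ on $\mathcal K\cap bQ$, while $\alpha(x)<\beta(x)$. A regularized maximum of $\alpha$ and $\beta$ in $Q$, extended by $\alpha$ outside $Q$, belongs to $\mathcal P(\mathcal K)$ and is strictly plurisubharmonic at $x$. This contradicts $x\in\mathfrak c(\mathcal K)$. So every class in the core is $1$-pseudoconcave, and then so is the core.

For the last assertion, take in $\mathbb P^1_z\times\C_w$ the set
\[
\mathcal K=(\mathbb P^1\times\{|w|=1\})\cup(\{0\}\times\{|w|\le1\}).
\]
It is a union of complex curves, so $\mathfrak n(\mathcal K)=\mathcal K$. Let $\chi$ be a smooth real function with compact support in the unit disc and $\chi(0)=1$. Put $\varphi=|w|^2+\chi(w)^2|z|^2$, the second term being understood as zero off the support of $\chi$. Near $z=0$ we have $\varphi_{w\bar w}=1+O(|z|^2)$, and the complex Hessian of $\varphi$ has determinant $\chi^2(1+O(|z|^2))$. Hence $\varphi\in\mathcal P(\mathcal K)$, and $\varphi$ is strictly plurisubharmonic at $(0,0)$.
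\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{Ar} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968), 277--291.

\bibitem{Ca84} D. Catlin, \emph{Global regularity of the $\bar\partial$-Neumann problem}, Proc. Sympos. Pure Math. 41 (1984), 39--49.

\bibitem{Ca87} D. Catlin, \emph{Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains}, Ann. of Math. 126 (1987), 131--191.

\bibitem{Ch} C. L. Childress, \emph{Weierstrass division in quasianalytic local rings}, Canad. J. Math. 28 (1976), 938--953.

\bibitem{DA} J. P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. 115 (1982), 615--637.

\bibitem{DF} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978), 371--384.

\bibitem{Du} R. Dujardin, \emph{Wermer examples and currents}, Geom. Funct. Anal. 20 (2010), 398--415.

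\bibitem{DL} J. Duval and N. Levenberg, \emph{Large polynomial hull with no analytic structure}, in: Complex analysis and geometry (Trento, 1995), Longman, 1997, 119--122.

\bibitem{FLZ} J. E. Forn{\ae}ss, L. Lee and Y. Zhang, \emph{Formal complex curves in real smooth hypersurfaces}, Illinois J. Math. 58 (2014), 1--10.

\bibitem{Fr} M. Freeman, \emph{Local complex foliation of real submanifolds}, Math. Ann. 209 (1974), 1--30.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Le} L. Lempert, \emph{On the boundary behavior of holomorphic mappings}, in: Contributions to several complex variables, Vieweg, 1986, 193--215.

\bibitem{PS} E. Poletsky and N. Shcherbina, \emph{Plurisubharmonically separable complex manifolds}, Proc. Amer. Math. Soc. 147 (2019), 2413--2424.

\bibitem{RS} A. Rainer and G. Schindl, \emph{Composition in ultradifferentiable classes}, Studia Math. 224 (2014), 97--131.

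\bibitem{Ro} H. Rossi, \emph{Holomorphically convex sets in several complex variables}, Ann. of Math. 74 (1961), 470--493.

\bibitem{Sh} N. Shcherbina, \emph{On compacts possessing strictly plurisubharmonic functions}, arXiv:2004.14469.

\bibitem{Si} N. Sibony, \emph{Levi problem in complex manifolds}, Math. Ann. 371 (2018), 1047--1067.

\bibitem{Sl86} Z. S{\l}odkowski, \emph{Local maximum property and $q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. 115 (1986), 105--130.

\bibitem{Sl19} Z. S{\l}odkowski, \emph{Pseudoconcave decompositions in complex manifolds}, Contemp. Math. 735 (2019), 239--259.

\bibitem{St} G. Stolzenberg, \emph{A hull with no analytic structure}, J. Math. Mech. 12 (1963), 103--111.

\bibitem{Sto} E. L. Stout, \emph{Polynomial convexity}, Birkh\"auser, 2007.

\bibitem{We} J. Wermer, \emph{Polynomially convex hulls and analyticity}, Ark. Mat. 20 (1982), 129--135.

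\bibitem{Ya} T. Yamanaka, \emph{Inverse map theorem in the ultra-$F$-differentiable class}, Proc. Japan Acad. Ser. A 65 (1989), 199--202.

\bibitem{YY} Y. Yang and Z. You, \emph{Foliations and laminar currents for $C^2$ maximal plurisubharmonic functions}, arXiv:2610.28262.

\end{thebibliography}
}

\end{document}
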